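\documentclass{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\zo}{\{0,1\}}
\newcommand{\Select}{\mathrm{Select}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}

\title{Pseudorandomness for Unordered Branching Programs\\ via Fourier Analysis and Evolving Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that seed length $O(\log^2 n)$ suffices for an explicit generator to fool \emph{all} oblivious, read-once branching programs of constant width and length $n$, whatever the order in which they read their input. Reingold, Steinke, and Vadhan (RANDOM 2013) proved this for permutation programs. For general programs the best bound was $O(\log^2 n\log\log n)$, due to Forbes and Kelley (FOCS 2018). For width $w$ and error $\eps$, our seed length is $O(\log w\cdot\log n\cdot\log(nw/\eps))$. The proof rests on a Fourier bound that does not depend on the length: at level $k$, the $7/4$th powers of the absolute Fourier coefficients sum to at most $(26w)^k$.

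For permutation programs of constant width, again in any order, we give a second generator. Its seed length is $O(\log n)$, which is optimal, for error $1/\mathrm{polylog}(n)$, and $O(\log^2 n/\log\log n)$ for error $1/\mathrm{poly}(n)$.
\end{abstract}

\section{Introduction}

Nisan's generator~\cite{Nisan} stretches $O(\log^2 n)$ random bits to $n$ bits that look uniform to any logspace algorithm reading them from left to right. Finding better generators for small space remains a central problem in pseudorandomness. The recently announced proof that $\mathrm{L}=\mathrm{BPL}$~\cite{OpenAI} does not proceed by constructing one.

The analyses of Nisan's generator and its relatives~\cite{INW,NZ} require the reading order to be known, and Nisan's generator can fail in other orders~\cite{Tzur}. Reingold, Steinke, and Vadhan~\cite{RSV} showed that pseudorandom restrictions~\cite{AW,GMRTV} avoid this requirement. They obtained seed length $O(\log^2 n)$, in any order, for \emph{permutation} branching programs of constant width. They also asked whether one can match, in any order, the bounds for a known order: $O(\log^2 n)$ for general programs, and $O(\log n)$ for permutation programs. We answer both questions affirmatively for every constant width.

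\subsection{Models and Earlier Generators}

An oblivious \textbf{branching program} of \textbf{width} $w$ keeps a state in $[w]$ and updates it as it reads input bits in a predetermined sequence. Our programs are \textbf{read-once}. We call a program \textbf{ordered} if it reads $x_1,\dots,x_n$ in turn, and \textbf{unordered} if the sequence is arbitrary and unknown to the generator. In a \textbf{permutation} program, every update is a bijection of $[w]$.

For general unordered programs, polylogarithmic seed length was obtained for width $3$ by Steinke, Vadhan, and Wan~\cite{SVW}, and for every constant width by Chattopadhyay, Hatami, Reingold, and Tal~\cite{CHRT}. The best bounds are due to Forbes and Kelley~\cite{FK}:
\[
O(\log^2 n\cdot\log(nw/\eps))\qquad\text{and}\qquad O(w\cdot\log\log n\cdot\log n\cdot\log(n/\eps)).
\]

For unordered permutation programs of constant width, the polarizing random walks of Chattopadhyay, Hatami, Hosseini, and Lovett~\cite{CHHL} give seed length $O(\log(n/\eps)(\log\log n+\log(1/\eps)))$. Lee, Pyne, and Vadhan~\cite{LPV} improved the dependence on the width. Lee and Viola~\cite{LV} obtained optimal seed length for products over a fixed $p$-group and, at constant error, over a fixed Dedekind group. Neither class includes the symmetric group $S_3$.

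For ordered permutation programs, a line of work~\cite{BRRY,KNP,De,Steinke} led to the seed length $O(\log n\cdot\log(w/\eps))$ of Cohen, Doron, and Goldgraber~\cite{CDG}. At error $1/n$, none of the bounds above for arbitrary constant-width permutation programs is $o(\log^2 n)$. Doron and Hoza~\cite{DH} highlight this barrier already for ordered programs.

\subsection{Our Results and Techniques}

Our main result removes the permutation hypothesis from the theorem of~\cite{RSV}.

\begin{theorem}[Main Result]\label{thm:main}
For all $n,w\ge2$ and $\eps\in(0,1)$, there is an explicit generator with seed length
\[O(\log w\cdot\log n\cdot\log(nw/\eps))\]
that fools all unordered, read-once branching programs of length $n$ and width $w$ with error $\eps$.
\end{theorem}

This replaces the factor $w\log\log n$ of Forbes and Kelley by $\log w$. For constant width it equals Nisan's seed length. If we keep the permutation hypothesis, we can shorten the seed.

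\begin{theorem}\label{thm:perm}
For every constant $w$, all sufficiently large $n$, and all $\eps\in[1/n,1)$, there is an explicit generator with seed length
\[O\left(w\log n\cdot\left(1+\frac{\log(1/\eps)}{\log\log n}\right)\right)\]
that fools all unordered, read-once permutation branching programs of length $n$ and width $w$ with error $\eps$.
\end{theorem}

Padding the program extends this to every $\eps=1/\mathrm{poly}(n)$. For $\eps\ge1/\mathrm{polylog}(n)$ the seed length is $O(\log n)$. This is optimal, since the outputs of a generator that fools parities with error below $1/2$ must span $\F_2^n$. The table compares seed lengths for constant width, omitting constant factors.

\begin{center}
\begin{tabular}{l|l|l|l}
& ordered & unordered & unordered (this paper)\\\hline
general, error $1/n$ & $\log^2n$ \cite{Nisan} & $\log^2n\log\log n$ \cite{FK} & $\log^2n$\\
permutation, constant error & $\log n$ \cite{KNP} & $\log n\log\log n$ \cite{CHHL} & $\log n$\\
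permutation, error $1/n$ & $\log^2n$ \cite{Nisan} & $\log^2n$ \cite{RSV} & $\log^2n/\log\log n$
\end{tabular}
\end{center}

The generator of Theorem~\ref{thm:main} is that of Forbes and Kelley with different parameters. What is new is the analysis. The earlier analyses for small width bound the sum of the absolute Fourier coefficients at level $k$. For regular programs, which include permutation programs, this sum is $w^{O(k)}$~\cite{RSV}. For general programs it is $O(\log n)^{wk}$~\cite{CHRT}, and the Tribes function shows that some dependence on $n$ is necessary. This is the source of the factor $w\log\log n$. We show that the dependence on $n$ disappears if the coefficients are raised to a suitable power below $2$.

\begin{theorem}\label{thm:fourier}
If $f:\zo^n\to\zo$ is computed by an unordered, read-once branching program of width $w$, then for every $k\ge0$,
\[\sum_{|s|=k}|\widehat f(s)|^{7/4}\le(26w)^k\cdot\E[f]^{3/2}.\]
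\end{theorem}

It follows that the \emph{small} low-order coefficients have little total $\ell_2$ mass. Forbes and Kelley, building on Haramaty, Lee, and Viola~\cite{HLV}, expand the program from left to right and stop expanding a monomial when its degree reaches $k$. We also stop when its coefficient becomes small. For constant width only $\mathrm{poly}(n/\eps)$ monomials are then produced, and a small-bias distribution handles all of them.

For Theorem~\ref{thm:perm}, each round assigns all but a $(\log n)^{-\Omega(1)}$ fraction of the remaining bits, so $O(\log n/\log\log n)$ rounds suffice. We simulate the restricted program by the evolving set process of Morris and Peres~\cite{MP}. Cheng and Wu~\cite{CW} used this process, with the potential function of Lemma~\ref{lem:queries}, to estimate the acceptance probability of a given regular program. We show that under a random restriction the process is described by a small number of very short programs. After hashing, there are so few short programs that one random sample space fools all of them. We choose this sample space once and use it in every round. Pairing one long seed with many short seeds goes back to Nisan and Zuckerman~\cite{NZ}.

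\subsection{Organization}

Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:fourier} proves Theorem~\ref{thm:fourier}. Section~\ref{sec:restrict} analyses one restriction, and Section~\ref{sec:prg} iterates it to prove Theorem~\ref{thm:main}. Section~\ref{sec:perm} proves Theorem~\ref{thm:perm} and does not depend on Sections~\ref{sec:fourier}--\ref{sec:prg}. Section~\ref{sec:further} describes what remains open.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$, and $U$ denotes a uniformly random string. We identify subsets of $[n]$ with strings in $\zo^n$. A random variable $X$ \textbf{fools} $f$ with error $\eps$ if $|\E f(X)-\E f(U)|\le\eps$. A generator with seed length $s$ and output length $n$ is \textbf{explicit} if it runs in time $\mathrm{poly}(n,s)$ and space $O(s+\log n)$.

\subsection{Branching Programs}

A width-$w$ \textbf{program} on inputs $x\in\Sigma^n$ has a start state in $[w]$, a set $A\subseteq[w]$ of accept states, and a sequence of steps. Step $i$ specifies a coordinate $j_i$ and maps $B_i[\sigma]:[w]\to[w]$ for $\sigma\in\Sigma$, and it applies $B_i[x_{j_i}]$ to the state. We identify the program with the indicator function of ending in $A$. Unless stated otherwise, $\Sigma=\zo$, there are $n$ steps, and the coordinates $j_i$ are distinct.

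Fixing an input bit amounts to making the two maps of one step equal. This preserves both the width and the permutation property. All our hypotheses on input distributions are invariant under permuting the coordinates. In the analysis of a restriction we may therefore assume that the program is ordered.

\subsection{Fourier Analysis}

For $s\subseteq[n]$, let $\chi_s(x)=(-1)^{\sum_{i\in s}x_i}$ and $\widehat f(s)=\E[f(U)\chi_s(U)]$. Then $f=\sum_s\widehat f(s)\chi_s$, and Parseval's identity says that $\sum_s\widehat f(s)^2=\E[f^2]$.

Let $f$ be an ordered program. Let $g_{i,v}(x_1,\dots,x_i)$ indicate that the state after $i$ steps is $v$. Let $h_{i,v}(x_{i+1},\dots,x_n)$ indicate that the remaining steps lead from $v$ to $A$. Both functions are width-$w$ programs, and for each $i$,
\begin{equation}\label{eq:split}
f=\sum_{v\in[w]}g_{i,v}\cdot h_{i,v}.
\end{equation}

\subsection{Small-Bias Distributions}

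A random variable $X\in\zo^n$ is \textbf{$\delta$-biased} if $|\E\chi_s(X)|\le\delta$ for all $s\ne\emptyset$. Each assignment to $j$ of its coordinates then has probability within $\delta$ of $2^{-j}$. A random string is \textbf{$\delta$-almost $j$-wise uniform} if any $j$ of its symbols are within statistical distance $\delta$ of uniform.

We use two explicit generators from~\cite{NN,AGHP}. A $\delta$-biased string of $n$ bits needs $O(\log(n/\delta))$ random bits. A $\delta$-almost $j$-wise uniform string of $n$ symbols, each of $a$ bits, needs $O(ja+\log(1/\delta)+\log\log n)$ random bits.

\section{Fourier Analysis of General Branching Programs}\label{sec:fourier}

Fix an ordered program $f$ and let $\mu=\E[f]$. Write $p_i(v)=\E[g_{i,v}]$ and $q_i(v)=\E[h_{i,v}]$. For $0\le i<n$, define
\[d_i(v)=\tfrac12\Big(q_{i+1}\big(B_{i+1}[0](v)\big)-q_{i+1}\big(B_{i+1}[1](v)\big)\Big).\]
The two successors of $v$ accept with probabilities $q_i(v)\pm d_i(v)$. In particular, $|d_i(v)|\le q_i(v)$.

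Braverman, Rao, Raz, and Yehudayoff~\cite{BRRY} bound $\sum_{i,v}|d_i(v)|$ for regular programs by tracking the pairwise distances between the values $q_i(v)$; see~\cite{SVW} for an extension beyond regular programs. The first potential in the next proof is a variant of theirs, cut off below a scale $\lambda$. The resulting bound depends on neither the length nor the width.

\begin{lemma}\label{lem:weight}
Every ordered program satisfies
\[\sum_{0\le i<n}\ \sum_{v\in[w]}p_i(v)^{3/2}\,|d_i(v)|^{7/4}\le26\,\mu^{3/2}.\]
\end{lemma}

\begin{proof}
Run the program on two independent uniform inputs, and let $V_i$ and $V_i'$ be the states after $i$ steps. Then $M_i=q_i(V_i)$ and $M_i'=q_i(V_i')$ are independent martingales starting at $\mu$. Fix $\lambda>0$ and set
\[\Psi_i=\min\{M_i,\ M_i',\ M_iM_i'/\lambda\}.\]
This is a minimum of three nonnegative martingales, so it is a nonnegative supermartingale. Also $\Psi_0\le\mu^2/\lambda$.

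Suppose that $V_i=V_i'=v$ and $q_i(v)\ge\lambda$. Then $\Psi_i=q_i(v)$. The quantity $\min\{M_{i+1},M_{i+1}'\}$ is at least $\Psi_{i+1}$, and it equals $q_i(v)+|d_i(v)|$ with probability $1/4$ and $q_i(v)-|d_i(v)|$ otherwise. So $\Psi$ drops by at least $|d_i(v)|/2$ in expectation. Summing the expected drops gives
\begin{equation}\label{eq:pair}
\sum_{(i,v):\,q_i(v)\ge\lambda}p_i(v)^2\,|d_i(v)|\le2\mu^2/\lambda.
\end{equation}

Next let $\varphi(x)=x(8\lambda-x)$ for $0\le x\le4\lambda$, and $\varphi(x)=16\lambda^2$ for $x>4\lambda$. This function is concave, so $\varphi(M_i)$ is a nonnegative supermartingale. Also $\varphi(M_0)\le8\lambda\mu$. If $V_i=v$ and $q_i(v)\le2\lambda$, then both possible values of $M_{i+1}$ lie in $[0,4\lambda]$, and the expected drop is exactly $d_i(v)^2$. Hence
\begin{equation}\label{eq:var}
\sum_{(i,v):\,q_i(v)\le2\lambda}p_i(v)\,d_i(v)^2\le8\lambda\mu.
\end{equation}

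By \eqref{eq:pair}, \eqref{eq:var}, and the Cauchy--Schwarz inequality,
\[\sum_{(i,v):\,\lambda<q_i(v)\le2\lambda}p_i(v)^{3/2}\,|d_i(v)|^{3/2}\le4\mu^{3/2}.\]
Every pair in this sum has $|d_i(v)|^{1/4}\le(2\lambda)^{1/4}$, and pairs with $q_i(v)=0$ have $d_i(v)=0$. Summing over $\lambda=\frac12,\frac14,\dots$ bounds the sum in the lemma by $4\mu^{3/2}/(1-2^{-1/4})\le26\mu^{3/2}$.
\end{proof}

The exponent of $p_i(v)$ in Lemma~\ref{lem:weight} equals the exponent of $\mu$. We can therefore induct on the level as in~\cite{RSV}, carrying the acceptance probability through the induction as in~\cite{CHRT,LPV}.

\begin{proof}[Proof of Theorem~\ref{thm:fourier}]
Permuting the variables does not change either side, so assume that the program is ordered. For $k=0$ the claim is $\mu^{7/4}\le\mu^{3/2}$. Suppose that it holds at level $k$ for all width-$w$ programs. For $s\subseteq[i]$, equation~\eqref{eq:split} gives
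\[\widehat f(s\cup\{i+1\})=\sum_v\widehat{g_{i,v}}(s)\,d_i(v).\]
By convexity, $|\sum_{v\in[w]}y_v|^{7/4}\le w\sum_v|y_v|^{7/4}$. Grouping the sets of size $k+1$ by their largest element, we get
\begin{align*}
\sum_{|s|=k+1}|\widehat f(s)|^{7/4}
&\le w\sum_{i,v}|d_i(v)|^{7/4}\sum_{s\subseteq[i],\,|s|=k}|\widehat{g_{i,v}}(s)|^{7/4}\\
&\le w\,(26w)^k\sum_{i,v}|d_i(v)|^{7/4}\,p_i(v)^{3/2}&&\text{(by induction)}\\
&\le(26w)^{k+1}\mu^{3/2}&&\text{(by Lemma~\ref{lem:weight}).}\qedhere
\end{align*}
\end{proof}

\section{Pseudorandom Restrictions}\label{sec:restrict}

For $t,x,y\in\zo^n$, let $\Select(t,x,y)$ be the string that agrees with $x$ on $t$ and with $y$ elsewhere. We show that about half of the input bits can be assigned by a small-bias distribution.

\begin{theorem}[Main Lemma]\label{thm:onestep}
Let $f$ be an unordered program of length $n$ and width $w$, and let $k\ge1$ be an integer. Let $T$, $X$, and $U$ be independent, where $T$ and $X$ are $\delta$-biased with $\delta\le(52w)^{-9k}/n$. Then
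\[\big|\E f(\Select(T,X,U))-\E f(U)\big|\le3n\sqrt w\cdot2^{-k/2}.\]
\end{theorem}

Assume that $f$ is ordered. For a nonempty set $s$ with largest element $i$, define the vector
\[a_s=\big(\widehat{g_{i,v}}(s)\big)_{v\in[w]}.\]
We use the Euclidean norm. By Parseval's identity, for each $i$,
\begin{equation}\label{eq:parseval}
\sum_{s:\,\max s=i}\|a_s\|^2\le\sum_vp_i(v)=1.
\end{equation}
Write $h_i=(h_{i,v})_{v\in[w]}$. The next lemma is a sparse version of the decomposition in~\cite{FK}.

\begin{lemma}\label{lem:decomp}
There are families $\cL,\cH_1,\dots,\cH_n$ of subsets of $[n]$, each with at most $2n(52w)^{8k}$ members, such that $\emptyset\in\cL$ and
\begin{equation}\label{eq:decomp}
f=\sum_{s\in\cL}\widehat f(s)\chi_s+\sum_{i=1}^n\Big\langle\sum_{s\in\cH_i}\chi_s\,a_s,\ h_i\Big\rangle.
\end{equation}
Moreover, every $s\in\cH_i$ has $\max s=i$ and $|s|\le k$, and
\[\sum_{s\in\cH_i,\ |s|<k}\|a_s\|^2\le2^{-k}.\]
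\end{lemma}

\begin{proof}
Let $\theta=(52w)^{-4k}$, and write $s^-$ for $s$ with its largest element removed. Define $\cL$ recursively. It contains $\emptyset$, and it contains a nonempty set $s$ exactly when
\[s^-\in\cL,\qquad|s|<k,\qquad\text{and}\qquad\|a_s\|\ge\theta.\]
Let $\cH_i$ consist of the sets $s\notin\cL$ with $\max s=i$ and $s^-\in\cL$. Such sets have size at most $k$. By \eqref{eq:parseval}, $|\cL|\le1+n\theta^{-2}\le2n(52w)^{8k}$. The map $s\mapsto s^-$ is injective on $\cH_i$, so $|\cH_i|\le|\cL|$.

Every set $u\notin\cL$ has a shortest initial segment outside $\cL$. So there is exactly one $i$ with $u\cap[i]\in\cH_i$. For $s\in\cH_i$, equation~\eqref{eq:split} shows that the terms $\widehat f(u)\chi_u$ with $u\cap[i]=s$ sum to $\chi_s\langle a_s,h_i\rangle$. This proves~\eqref{eq:decomp}.

Finally, if $s\in\cH_i$ and $|s|<k$, then $\|a_s\|<\theta$. The Euclidean norm is at most the $\ell_{7/4}$ norm. Applying Theorem~\ref{thm:fourier} to each $g_{i,v}$ therefore gives
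\begin{align*}
\sum_{s\in\cH_i,\ |s|<k}\|a_s\|^2
&\le\theta^{1/4}\sum_v\sum_{s\subseteq[i],\,|s|<k}|\widehat{g_{i,v}}(s)|^{7/4}\\
&\le\theta^{1/4}\sum_vp_i(v)^{3/2}\sum_{j<k}(26w)^j
\ \le\ \theta^{1/4}(26w)^k=2^{-k}.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:onestep}]
We evaluate \eqref{eq:decomp} at $Y=\Select(T,X,U)$. By the choice of $\delta$, each of $\delta$, $\delta|\cL|$, and $\delta|\cH_i|$ is at most $2^{-k}$. For $s\ne\emptyset$ we have $|\E\chi_s(Y)|=\PP[s\subseteq T]\cdot|\E\chi_s(X)|\le\delta$. So the first sum in \eqref{eq:decomp} has expectation within $2^{-k}$ of $\widehat f(\emptyset)=\E f(U)$.

Now fix $T$ and $X$, and consider the $i$th inner product. Its two arguments depend on disjoint coordinates of $U$, and $\|\E_Uh_i(Y)\|\le\sqrt w$. Its expectation over $U$ therefore has absolute value at most $\sqrt w\,\|R_i\|$, where
\[R_i=\sum_{s\in\cH_i,\ s\subseteq T}\chi_s(X)\,a_s.\]
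Expanding the square and using the bias of $X$ gives
\[\E\|R_i\|^2\le\sum_{s\in\cH_i}\PP[s\subseteq T]\,\|a_s\|^2+\delta\Big(\sum_{s\in\cH_i}\|a_s\|\Big)^2.\]
In the first sum, sets of size $k$ contribute at most $2^{-k}+\delta$ by \eqref{eq:parseval}, and smaller sets contribute at most $2^{-k}$ by Lemma~\ref{lem:decomp}. The last term is at most $\delta|\cH_i|$, by Cauchy--Schwarz and \eqref{eq:parseval}. Thus $\E\|R_i\|^2\le4\cdot2^{-k}$, and so $\E\|R_i\|\le2\cdot2^{-k/2}$. The total error is at most $2^{-k}+2n\sqrt w\,2^{-k/2}\le3n\sqrt w\,2^{-k/2}$.
\end{proof}

\section{The Pseudorandom Generator}\label{sec:prg}

We iterate the restriction, as in~\cite{GMRTV,RSV,FK}.

\begin{quote}
\begin{center}\textbf{Generator for general programs}\end{center}
\begin{enumerate}
\item Set $r=2\lceil\log n\rceil+2$, $k=2\lceil\log(4rn\sqrt w/\eps)\rceil$, and $\delta=(52w)^{-9k}/n$.
\item Sample independent $\delta$-biased strings $T_1,X_1,\dots,T_r,X_r$ and $Y_r$ in $\zo^n$.
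\item For $j=r,\dots,1$, let $Y_{j-1}=\Select(T_j,X_j,Y_j)$.
\item Output $Y_0$.
\end{enumerate}
\end{quote}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The seed length is $O(r\log(n/\delta))=O(\log n\cdot\log w\cdot\log(nw/\eps))$. Each output bit is determined by the corresponding bits of the sampled strings, so the generator is explicit.

Let $G_j$ be the output when $Y_j$ is replaced by an independent uniform string. Then $G_0$ is uniform. Once $T_1,X_1,\dots,T_{j-1},X_{j-1}$ are fixed, $f(Y_0)$ is a width-$w$ program in $Y_{j-1}$. By Theorem~\ref{thm:onestep},
\[|\E f(G_j)-\E f(G_{j-1})|\le3n\sqrt w\,2^{-k/2}\le3\eps/(4r).\]

It remains to compare $G_r$ with the actual output. They differ only on the coordinates outside $T_1\cup\dots\cup T_r$. A given set of $k$ coordinates avoids $T_j$ with probability at most $2^{-k}+\delta\le2^{-k/2}$. So the probability that at least $k$ coordinates avoid every $T_j$ is at most $n^k2^{-kr/2}\le2^{-k}$. On any set of fewer than $k$ coordinates, $Y_r$ is within distance $2^k\delta\le2^{-k}$ of uniform. The total error is at most $3\eps/4+2\cdot2^{-k}\le\eps$.
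\end{proof}

\section{Permutation Branching Programs}\label{sec:perm}

Throughout this section, $w$ is a constant, $n$ is sufficiently large in terms of $w$, and
\[L=\log n,\qquad m=\lfloor L^{1/10}\rfloor.\]
Let $b$ be the largest power of two with $(2b^2+2)^w\le m$. Then $\log b=\Theta((\log L)/w)$ and $b\ge w^2\log L$. Let $\Sigma=\zo^{1+\log b}$, so that $|\Sigma|=2b\le m$. Implied constants do not depend on $w$.

\subsection{Short Programs}

\begin{definition}
A read-once program on $\Sigma^n$ is \textbf{$k$-short} if it has width at most $m$ and reads at most $km$ of the $n$ coordinates, in any fixed order.
\end{definition}

Our generator for short programs takes a long \textbf{key} and a short seed. A good key works for all short programs at once. It can therefore be reused against programs that depend on it.

\begin{lemma}\label{lem:short}
For every integer $k$ with $\log L\le k\le L^2$, there is an explicit function $H$ that maps a key of $O(kL^{2/3})$ bits and a seed of $O(k)$ bits to $\Sigma^n$ and has the following property. All but a $2^{-k}$ fraction of the keys $\phi$ are \textbf{good}, meaning that $H(\phi,U)$ fools every $k$-short program with error $2^{-k}$.
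\end{lemma}

\begin{proof}
Let $K=km$, and let $\beta$ be the least power of two with $\beta\ge K^4$. Let $j=\lceil k/\log K\rceil$ and $\delta=K^{-4j}$. Since $\log K=O(\log L)$, we have $k\le j\log K=O(k)$.

Let $P:\zo^\ell\to\Sigma^\beta$ generate an exactly $K$-wise uniform string, by evaluating a polynomial of degree less than $K$ on $\F_\beta$ and truncating the values. We take $\ell=\Theta(K\log K)$ of the form $2\cdot3^e$, ignoring surplus input bits. Then $x^\ell+x^{\ell/2}+1$ is irreducible over $\F_2$ and gives an explicit representation of $\F_{2^\ell}$. Let $d=2m^4+2$, and let $N$ be the least power of two with $N\ge d^28^k$. Note that $\log N=O(k)$, so $N\le2^\ell$.

The key is a polynomial $\phi$ of degree less than $d$ over $\F_{2^\ell}$. It has $d\ell=O(km^5\log L)=O(kL^{2/3})$ bits. The seed specifies three independent objects, each with $O(k)$ bits:
\begin{itemize}
\item a uniform element $y$ of a fixed $N$-element subset of $\F_{2^\ell}$;
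\item a $\delta$-almost $2j$-wise uniform function $\eta:[n]\to[\beta]$;
\item a $\delta$-almost $2j$-wise uniform string $W\in\Sigma^n$.
\end{itemize}
Let $Y=P(\phi(y))$. The $i$th output symbol is $Y_{\eta(i)}\oplus W_i$.

\emph{Replacing $Y$ by a uniform string.} Let $\mathcal F$ be the family of width-$m$ programs on $\Sigma^\beta$ with $K$ steps, where coordinates may be read repeatedly. Counting coordinates, transition tables, and start and accept states gives
\[\log|\mathcal F|\le K(\log\beta+m^2\log m)+2m\le km^4.\]
Fix $F\in\mathcal F$. For a random key, the $N$ values $F(P(\phi(y)))$ are $d$-wise independent. Each has mean $\E F(U)$, because $F$ reads at most $K$ coordinates. By Lemma~\ref{lem:tail}, their average differs from $\E F(U)$ by more than $2^{-k-1}$ with probability at most $(d^24^k/N)^{d/2}\le2^{-k(m^4+1)}$. By a union bound, for all but a $2^{-k}$ fraction of the keys, $Y$ fools every $F\in\mathcal F$ with error $2^{-k-1}$.

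Fix such a key and a $k$-short program. For every value of $\eta$ and $W$, the output of the program is a function of $Y$ that belongs to $\mathcal F$. So making $Y$ uniform changes the acceptance probability by at most $2^{-k-1}$.

\emph{Collisions.} Now let $Y$ be uniform, and let $J$ be the set of coordinates that the program reads. Call $i\in J$ a \emph{repeat} if $\eta(i)=\eta(i')$ for some smaller $i'\in J$. There are at most $K^{2j}$ ways to choose $j$ distinct repeats and their partners. Each choice occurs with probability at most $\beta^{-j}+\delta$. So there are fewer than $j$ repeats, except with probability $2K^{-2j}$.

In that case, fewer than $2j$ coordinates of $J$ share their value of $\eta$ with another coordinate of $J$. On those coordinates $W$ is within distance $\delta$ of uniform, and every other coordinate of $J$ has its own entry of $Y$. Overall, the output restricted to $J$ is within distance $2K^{-2j}+\delta\le3\cdot4^{-k}\le2^{-k-1}$ of uniform.
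\end{proof}

\subsection{Evolving Sets}

Interpret two symbols of $\Sigma$ as $*$, another $b-1$ as $0$, and the remaining $b-1$ as $1$. A string $z\in\Sigma^n$ then describes a restriction. Write $z\circ U$ for the result of replacing its stars by uniform bits. If $z$ is uniform in $\Sigma^n$, then $z\circ U$ is uniform in $\zo^n$.

Fix an ordered permutation program $f$ of width $w$. By renaming the states after each step, we may assume that every $B_i[0]$ is the identity. Write $\pi_i=B_i[1]$. Given $z\in\Sigma^n$ and coins $c\in\zo^n$, let $S_0$ consist of the start state, and let
\[
S_i=\begin{cases}
S_{i-1}&\text{if }z_i=0,\\
\pi_i(S_{i-1})&\text{if }z_i=1,\\
S_{i-1}\cap\pi_i(S_{i-1})&\text{if }z_i=*\text{ and }c_i=0,\\
S_{i-1}\cup\pi_i(S_{i-1})&\text{if }z_i=*\text{ and }c_i=1.
\end{cases}
\]
Since $1_{S\cap S'}+1_{S\cup S'}=1_S+1_{S'}$, induction on $i$ shows that $\PP_c[v\in S_i]$ is the probability that the program is in state $v$ after $i$ steps on input $z\circ U$. So for every $z$,
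\begin{equation}\label{eq:evolve}
\E_Uf(z\circ U)=\E_c|S_n\cap A|.
\end{equation}

Call step $i$ a \textbf{query} if $\pi_i(S_{i-1})\ne S_{i-1}$. At any other step, $S_i=S_{i-1}$ regardless of $z_i$ and $c_i$. We show that there are few queries, and that they can occur at few places.

\begin{lemma}\label{lem:queries}
For uniform $z$ and $c$ and every integer $k\ge1$, the probability of at least $kbw^2$ queries is at most $4^{-k}$.
\end{lemma}

\begin{proof}
The potential $|S_i|(w-|S_i|)$ lies in $[0,w^2/4]$ and changes only at queries with $z_i=*$. At such a step the size of the set moves up or down, with equal probability, by $e=|\pi_i(S_{i-1})\setminus S_{i-1}|\ge1$. The potential then drops by $e^2$ in expectation. Whether step $i$ is a query is determined before $z_i$ is read, so each query lowers the expected potential by at least $1/b$.

Conditioned on any history, the expected number of further queries is therefore at most $bw^2/4$. By Markov's inequality, at least $bw^2$ further queries occur with probability at most $1/4$. Applying this $k$ times in succession proves the lemma.
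\end{proof}

The next proof tracks the growth of the group generated by an interval of steps, an idea used for ordered programs by Kouck\'y, Nimbhorkar, and Pudl\'ak~\cite{KNP}.

\begin{lemma}\label{lem:local}
For all $0\le i\le n$ and $t\ge0$, there is a set $J(i,t)$ of at most $(t+1)^{w-1}$ indices that contains the first $t$ queries after step $i$, for every $z$ and $c$.
\end{lemma}

\begin{proof}
For $i<i'$, write $i\to i'$ if some subset of $[w]$ is invariant under $\pi_{i+1},\dots,\pi_{i'-1}$ but not under $\pi_{i'}$. If $i'$ is the first query after step $i$, then $S_i$ is such a subset. So we may take $J(i,t)$ to be the set of indices reachable from $i$ by at most $t$ arrows.

Let $\rk(i,i')$ be $w$ minus the number of orbits of the group generated by $\pi_{i+1},\dots,\pi_{i'}$. Two facts follow from the definitions:
\begin{enumerate}
\item[(a)] if $i\to i'$, then $\rk(i,i')>\rk(i,i'-1)$;
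\item[(b)] if $i\to i'$ and $i\le e<i'$, then $e\to i'$.
\end{enumerate}
We claim that if $i\le i^*$ and $\rk(i,i^*)\le\rho$, then $|J(i,t)\cap[i,i^*]|\le\binom{t+\rho}{\rho}$. Taking $i^*=n$ and $\rho=w-1$ proves the lemma.

We induct on $t+\rho$. If $t=0$ or $\rk(i,i^*)=0$, the only reachable index in $[i,i^*]$ is $i$. Otherwise, let $e>i$ be least with $\rk(i,e)=\rk(i,i^*)$. Since $\rk(i,e-1)\le\rho-1$, at most $\binom{t+\rho-1}{\rho-1}$ reachable indices lie in $[i,e-1]$.

A path from $i$ that ends in $(e,i^*]$ contains an arrow $i_1\to i_2$ with $i_1\le e<i_2$. By (a), this is not its first arrow. By (b), $e\to i_2$. Hence every reachable index in $[e,i^*]$ belongs to $J(e,t-1)$. Since $\rk(e,i^*)\le\rho$, there are at most $\binom{t-1+\rho}{\rho}$ such indices. The two bounds sum to $\binom{t+\rho}{\rho}$.
\end{proof}

Listing all possible sequences of queries would give too many cases. We therefore record only every $b^2$th query.

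\begin{lemma}\label{lem:permstep}
Let $k\ge\log L$ be an integer, and let $Z\in\Sigma^n$ fool every $k$-short program with error $4^{-k}$. Then every unordered permutation program $f$ of width $w$ satisfies
\[|\E f(Z\circ U)-\E f(U)|\le3w\cdot2^{-k}.\]
\end{lemma}

\begin{proof}
Assume that $f$ is ordered. Let $t=b^2$ and $g=\lceil kw^2/b\rceil$. Then $gt\ge kbw^2$. Also, since $b\ge w^2\log L$,
\[g\log m\le\left(\frac k{\log L}+1\right)\frac{\log L}{10}\le k.\]

Fix the coins $c$. The \emph{checkpoints} of a run are $(0,S_0)$ and the pairs $(i,S_i)$ for which $i$ is query number $t,2t,3t,\dots$. A run with fewer than $gt$ queries has a \emph{transcript}, consisting of its checkpoints followed by the final set $S_n$. Other runs have no transcript.

A transcript has at most $g$ entries after $(0,S_0)$. By Lemma~\ref{lem:local}, each entry has at most $2^w((t+1)^{w-1}+1)\le m$ possible values, given the preceding one. So there are at most $m^g\le2^k$ possible transcripts.

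For each possible transcript $\gamma$, a $k$-short program decides whether $z$ produces $\gamma$. Between consecutive checkpoints $(i,S)$ and $(i',S')$ of $\gamma$, it reads the coordinates in $J(i,t)\cap(i,i']$ in increasing order. After the last checkpoint $(i,S)$, it reads those in $J(i,t)\cap(i,n]$. It stores the current set and the number of queries since the last checkpoint. It rejects if this number reaches $t$ anywhere other than at a checkpoint of $\gamma$. At each checkpoint it checks that the number has just reached $t$ and that the set is correct, and then resets the number. Finally it checks $S_n$.

As long as the number is below $t$, the next query lies in $J(i,t)$. The skipped steps are thus not queries, and the simulation is correct. The program is read-once, has width at most $2^wt+1\le m$, and reads at most $gm\le km$ coordinates.

For every $c$, it follows that
\[\sum_\gamma\big|\PP[Z\text{ produces }\gamma]-\PP[\text{a uniform }z\text{ produces }\gamma]\big|\le2^k\cdot4^{-k}=2^{-k}.\]
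Now average over $c$. By Lemma~\ref{lem:queries}, a uniform $z$ has no transcript with probability at most $4^{-k}$. So $Z$ has no transcript with probability at most $4^{-k}+2^{-k}$. The quantity $|S_n\cap A|$ lies in $[0,w]$ and is determined by the transcript when there is one. By \eqref{eq:evolve}, the error is at most $w2^{-k}+w(4^{-k}+2^{-k})\le3w2^{-k}$.
\end{proof}

\subsection{The Generator}

\begin{quote}
\begin{center}\textbf{Generator for permutation programs}\end{center}
\begin{enumerate}
\item Set $k=\lceil\log(1/\eps)+2\log L\rceil$ and $r=\lceil6L/\log b\rceil$. Let $H$ be given by Lemma~\ref{lem:short} with parameter $2k$.
\item Sample one key $\phi$ and independent seeds $y_1,\dots,y_r$. Let $Z^{(j)}=H(\phi,y_j)$.
\item For each $i\in[n]$, output the first of $Z^{(1)}_i,\dots,Z^{(r)}_i$ that is not a star. If all are stars, output $0$.
\end{enumerate}
\end{quote}

\begin{proof}[Proof of Theorem~\ref{thm:perm}]
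Since $\eps\ge1/n$, we have $\log L\le2k\le L^2$, so Lemma~\ref{lem:short} applies. The generator is explicit, and its seed length is
\[O(kL^{2/3})+O(rk)=O\left(\frac{wkL}{\log L}\right)=O\left(wL\left(1+\frac{\log(1/\eps)}{\log L}\right)\right).\]

The key is good except with probability $4^{-k}$. Fix a good key. The strings $Z^{(j)}$ are then independent, and each satisfies the hypothesis of Lemma~\ref{lem:permstep}. Let $G_j$ be obtained by applying the first $j$ restrictions and filling the remaining stars with uniform bits. Fixing $Z^{(1)},\dots,Z^{(j-1)}$ leaves a permutation program of width $w$. So Lemma~\ref{lem:permstep} gives $|\E f(G_j)-\E f(G_{j-1})|\le3w2^{-k}$.

A short program can test whether a given symbol is a star, so $\PP[Z^{(j)}_i=*]\le1/b+4^{-k}\le b^{-1/2}$. Hence some star survives all $r$ rounds with probability at most $nb^{-r/2}\le n^{-2}$. Otherwise the output equals $G_r$.

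Since $G_0$ is uniform, the total error is at most $4^{-k}+3wr2^{-k}+n^{-2}$. This is at most $\eps$ for large $n$, because $2^{-k}\le\eps/L^2$, $r=O(L)$, and $\eps\ge1/n$.
\end{proof}

\section{Further Work}\label{sec:further}

For growing width, Theorem~\ref{thm:main} falls short of Nisan's seed length by a factor of $\log w$. We do not know how to remove it. The limitations of small-bias distributions with noise proved by Derksen, Ivanov, Lee, and Viola~\cite{DILV} suggest that one must use more about $X$ than its bias.

For permutation programs of constant width, the optimal seed length would be $O(\log(n/\eps))$ for every $\eps$. Theorem~\ref{thm:perm} attains it only for $\eps\ge1/\mathrm{polylog}(n)$. Our key grows polynomially with $b$, which limits each round to $b=\mathrm{polylog}(n)$ and the saving to a factor of $\log\log n$.

We also leave open whether Theorem~\ref{thm:perm} extends to unordered regular programs. Regularity is lost when bits are fixed, so the proof of Lemma~\ref{lem:queries} does not apply to the programs that arise in later rounds.

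\appendix
\section{Limited Independence}

The following moment bound is standard; see, for example, \cite[Lemma B.1]{RSV}.

\begin{lemma}\label{lem:tail}
Let $d$ be even, and let $X_1,\dots,X_N\in[0,1]$ be $d$-wise independent with common mean $\mu$. For every $\zeta>0$,
\[\PP\left[\Big|\frac1N\sum_iX_i-\mu\Big|>\zeta\right]\le\left(\frac{d^2}{4N\zeta^2}\right)^{d/2}.\]
\end{lemma}

\begin{proof}
Expand $\E[(\sum_i(X_i-\mu))^d]$ as a sum over $d$-tuples of indices. A tuple in which some index occurs exactly once contributes $0$. Every other tuple has at most $d/2$ distinct indices and contributes at most $1$. There are at most $N^{d/2}(d/2)^d$ such tuples. Markov's inequality with threshold $(N\zeta)^d$ gives the bound.
\end{proof}

\end{document}
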